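\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{question}[thm]{Question}
\newtheorem{exs}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bGa}{\boldsymbol\Gamma}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\OC}{\bar{\mathcal O}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Gr}{Gr}
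\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cls}{cls}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Minimal tame actions of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to almost one-to-one extensions, the minimal tame dynamical systems of an irreducible lattice in a semisimple Lie group of real rank at least two. Every metrizable system of this kind is a regular almost one-to-one extension of a homogeneous space from an explicit list, and every space in the list is minimal and tame. In particular, a minimal proximal tame metrizable system of $\SL_n(\Z)$, $n\ge3$, is an almost one-to-one extension of a flag manifold. We also describe the minimal tame subshifts and the universal minimal tame system of such a lattice.
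\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An action of a group on a compact metric space is \emph{tame} if every sequence of group elements has a pointwise convergent subsequence. The notion goes back to K\"ohler \cite{Ko}. It can also be expressed through the size of the enveloping semigroup, through combinatorial independence \cite{KL}, or through representations on Banach spaces not containing $l_1$ \cite{GM-rose}. We refer to Glasner and Megrelishvili \cite{GM} for the general theory.

Minimal tame systems which carry an invariant probability measure are well understood. Such a system is an almost one-to-one extension of a homogeneous space of a compact group. This was proved for abelian groups in \cite{H,KL,Gl07} and for all groups by Glasner \cite{Gl18}. Fuhrmann, Glasner, J\"ager and Oertel \cite{FGJO} showed that the extension is \emph{regular}: almost every fibre is a single point. For recent work on the nonmetrizable case see \cite{HK}.

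Without an invariant measure much less is known. Glasner's structure theorem \cite{Gl18} (see also \cite{LR}) relates a minimal tame system to an isometric extension of a strongly proximal system, but it identifies neither this system nor the extension. In \cite[Section 8]{GM} attention is drawn to the universal minimal tame system $M_t$ of a group, and \cite[Question 4.2]{GM} asks which codings are tame. We know of no earlier description of $M_t$ for a discrete group which admits a tame action without an invariant measure.

Here we give such a description for higher rank lattices. Let $G_0$ be a connected semisimple Lie group with finite center, no compact factors and real rank at least two. Let $G$ be its universal cover and let $\Ga_0<G_0$ be an irreducible lattice. Our main result, Theorem \ref{t:main}, is the following.

\begin{quote}
\emph{Every minimal tame metrizable $\Ga_0$-system is a regular almost one-to-one extension of a standard system. Every standard system is minimal and tame.}
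\end{quote}

The \emph{standard} systems (Definition \ref{d:standard}) are explicit compact homogeneous spaces of groups $G\times K$ with $K$ compact. They include the flag manifolds $G/Q$, the minimal equicontinuous systems and, for $\SL_n(\Z)$, spheres and Hopf manifolds. So tameness alone forces a minimal action of the lattice to come from the Lie group, up to a compact group and an almost one-to-one extension.

This is a superrigidity theorem with no geometric assumption on the phase space. Known rigidity theorems treat particular kinds of tame actions: projective actions (Margulis \cite{Ma}), actions on the circle (Ghys \cite{Gh}), actions on dendrites (Duchesne and Monod \cite{DM}; these are tame by \cite{GM-tree}), and topological factors of flag manifolds (Dani \cite{Da}). We use none of these theorems, nor arithmeticity or property (T).

\medskip

Section \ref{s:prelim} fixes the notation. In Section \ref{s:riemann} we prove two continuity criteria for measurable maps into a tame system. The use of intersections of translates there, and again in Section \ref{s:regular}, adapts an idea of \cite{FGJO}; a related result on VC-sets is due to Simon \cite{Si}.

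In Section \ref{s:model} we construct a measurable equivariant map from a standard system into any given tame system, Theorem \ref{t:model}. In Section \ref{s:regular} we show that every such map is continuous almost everywhere, Theorem \ref{t:riemann}. In both sections we restrict equivariant maps to centralizers of singular elements, as Margulis does in his proof of superrigidity. The compactness provided by tameness replaces the algebraic structure of the target. The extension of a cocycle from root subgroups to $G$ is in the spirit of the geometric approach to cocycle rigidity of Damjanovi\'c and Katok \cite{DK}.

In Section \ref{s:structure} we invert the map and finish the proof. The contraction argument used there is modelled on the factor theorems of Margulis and Dani. The final Section \ref{s:cons} contains applications to proximal systems, to affine actions on duals of Rosenthal spaces, to subshifts and to $M_t(\Ga_0)$.

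\section{Preliminaries}\label{s:prelim}

Except in Theorem \ref{t:universal}, a \emph{system} is a nonempty compact metrizable space on which a countable group acts by homeomorphisms. Locally compact groups and their homogeneous spaces carry the Haar measure class. Measurable maps which agree almost everywhere are identified. Invariance of a measurable map under a group means that each element preserves it almost everywhere.

We use freely two facts from \cite{Ke}. A Borel homomorphism of Polish groups is continuous, and a continuous surjection of compact metric spaces has a Borel section.

\subsection{Tame systems and measurable maps}

Let $\Lambda$ be a countable group. A $\Lambda$-system $Y$ is tame if every sequence in $\Lambda$ has a subsequence which converges pointwise on $Y$. By \cite[Theorem 2.4]{GM} and a diagonal argument this agrees with \cite[Definition 3.1]{GM}.

For a standard $\sigma$-finite measure space $\Omega$, let $L^0(\Omega,Y)$ be the Polish space of measurable maps $\Omega\to Y$, with local convergence in measure. The group $\Lambda$ acts on it through the values. Orbit closures under $\Lambda$ are denoted by $\OC(\cdot)$. A \emph{separated pair} in $Y$ is a pair $(O_0,O_1)$ of open sets with disjoint closures.

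\begin{lem}\label{l:tame}
Let $Y$ be a tame $\Lambda$-system.
\begin{enumerate}
\item The space $\Prob(Y)$ of probability measures is a tame $\Lambda$-system, and $Y^m$ is a tame $\Lambda^m$-system.
\item For $\varphi\in L^0(\Omega,Y)$ the set $\OC(\varphi)$ is compact and is a tame system. The map $\varphi\mapsto\OC(\varphi)$ into the Polish space of compact subsets of $L^0(\Omega,Y)$ is Borel.
\item If $(O_0,O_1)$ is a separated pair, there is no sequence $(\ga_n)$ in $\Lambda$ such that $\bigcap_{i\le n}\ga_i^{-1}O_{w_i}\neq\emptyset$ for all $n$ and all $w\in\{0,1\}^n$.
\end{enumerate}
\end{lem}

\begin{proof}
A sequence which converges pointwise on $Y$ also converges pointwise on $\Prob(Y)$ and on $L^0(\Omega,Y)$, by dominated convergence. This gives (1) and the first part of (2). For an open set $U$ the set $\{\varphi:\OC(\varphi)\cap U\ne\emptyset\}$ is open, which gives the second part.

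Suppose that a sequence as in (3) exists. By compactness, for every $w\in\{0,1\}^{\mathbb N}$ there is $y$ with $\ga_ny\in\cls O_{w_n}$ for all $n$. Then no subsequence converges pointwise.
\end{proof}

\subsection{Semisimple groups}

Throughout, $G_0$, $G$ and $\Ga_0$ are as in the introduction. Let $Z$ be the kernel of $G\to G_0$ and let $\Ga<G$ be the preimage of $\Ga_0$. We regard $\Ga_0$-systems as $\Ga$-systems on which $Z$ acts trivially. Irreducibility means that $\Ga G_1$ is dense in $G$ for every nontrivial connected normal subgroup $G_1$.

Fix an Iwasawa decomposition $G=K_GAN$, so that $K_G/Z$ is compact. Let $M$ and $M'$ be the centralizer and the normalizer of $A$ in $K_G$. Put $P=MAN$ and let $V$ be the group opposite to $N$. For a simple restricted root $\al$ put $U_{\pm\al}=\exp(\g_{\pm\al}+\g_{\pm2\al})$, and let $L_\al$ be the connected Lie subgroup generated by $U_\al$ and $U_{-\al}$.

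Choose $a_0\in A$ such that all simple roots are positive on $\log a_0$. Choose $a_\al\in A$ such that $\al$ vanishes on $\log a_\al$ and the other simple roots are positive on it. The rank assumption gives $a_\al\ne e$. In a topological group we say that $h$ is \emph{contracted} by $a$ if $a^nha^{-n}\to e$ as $n\to+\infty$.

The following facts are standard for $G_0$ \cite[Chapters VI, VII]{Kn}, and they lift to $G$.
\begin{itemize}
\item[(G1)] The groups $V$ and $N$ consist of the elements contracted by $a_0$ and by $a_0^{-1}$, respectively. The groups $U_{-\al}$ generate $V$, the groups $U_\al$ generate $N$, and $V\cup N$ generates $G$.
\item[(G2)] The element $a_\al$ centralizes $L_\al$. We have $V=V^\al\rtimes U_{-\al}$, where $V^\al$ is the group of elements of $G$ contracted by $a_\al$, and $U_{-\al}$ is the centralizer of $a_\al$ in $V$.
\item[(G3)] $G=NM'AN$, and multiplication maps $V\times M\times A\times N$ diffeomorphically onto an open dense conull set.
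\item[(G4)] $L_\al$ contains an element $s_\al\in M'$ which represents the reflection in $\al$. If $w\in M'\setminus M$, then there is a simple root $\al$ such that $U_{-\al}\subset wNw^{-1}$ and $s_\al w$ is shorter than $w$ in the Weyl group $M'/M$.
\end{itemize}
By Moore's theorem \cite[Theorem 2.2.6]{Zi}, the group $N$ and every $a\in A\setminus\{e\}$ act ergodically on $\Ga\bs G=\Ga_0\bs G_0$.

\subsection{Standard systems}

\begin{defin}\label{d:standard}
A \emph{datum} $(K,\rho,\chi)$ consists of a compact metrizable group $K$, a homomorphism $\rho:\Ga\to K$, and a continuous homomorphism $\chi$ from $A$ to the center of $K$, such that $\rho(\Ga)\chi(A)$ is dense in $K$. Put
\begin{gather*}
\bG=G\times K,\qquad \bGa=\{(\ga,\rho(\ga)):\ga\in\Ga\},\qquad \bZ=\{(z,\rho(z)):z\in Z\},\\
S=\{(an,\chi(a)^{-1}):a\in A,\ n\in N\}.
\end{gather*}
A \emph{standard system} is a space $W=\bG/H$, where $H$ is a closed subgroup containing $S$ and $\bZ$, and where $\Ga$ acts through $\bGa$.
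\end{defin}

The group $\bZ$ is central in $\bG$, and $S\bZ$ is closed and cocompact. So $W$ is a $\Ga_0$-system.

\begin{exs}
\begin{enumerate}
\item For trivial $K$ we obtain, among others, the flag manifolds $G/Q$, where $Q\supset P$ is a parabolic subgroup.
\item For trivial $\chi$ and $H\supset G$ we obtain the minimal equicontinuous systems.
\item Let $G_0=\SL_n(\R)$, $K=\R_{>0}/2^{\Z}$ and $\chi(a)=a_{11}2^\Z$, and let $\rho$ be trivial. Letting $K$ act by scalars, we obtain the Hopf manifold $(\R^n\setminus\{0\})/2^{\Z}$.
\end{enumerate}
\end{exs}

Given a datum, we view $G$ and $K$ as subgroups of $\bG$. The group $\Ga$ always acts on $\bG$ through the lattice $\bGa$. We write
$$
\tilde a=(a,\chi(a)^{-1}),\qquad \tilde A=\{\tilde a:a\in A\},\qquad J=M\times K.
$$
The group $J$ centralizes $\tilde A$ and normalizes $S$. By (G3) we have $\bG=S(M'\times K)S$, and $\cC=VJS$ is open, dense and conull. Every $y\in\cC$ is uniquely, and continuously, a product $y=v'ujs$ with $v'\in V^\al$, $u\in U_{-\al}$, $j\in J$ and $s\in S$. We set
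$$
j(y)=j,\qquad r_\al(y)=uj .
$$
The element $j(y)$ does not depend on $\al$.

\begin{lem}\label{l:erg}
Let $a\in A\setminus\{e\}$.
\begin{enumerate}
\item A measurable function on $\bGa\bs\bG$ which is invariant under a conjugate of $\tilde a$ is invariant under $G$.
\item $\tilde A$ acts ergodically on $\bGa\bs\bG$.
\item For almost every $x\in\bGa\bs\bG$, each point of $xG$ is a limit point of the sequence $(x\tilde a^{-n})_{n\ge0}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that the function $f$ is bounded and $\tilde a$-invariant. By Mautner's lemma, $f$ is invariant under the elements of $G$ contracted by $a$ or by $a^{-1}$. They generate a nontrivial connected normal subgroup $G_1$. So $f$, as a function on $\bG$, is left invariant under the group $C=\cls(\bGa G_1)$. Since $\Ga$ is irreducible and $K$ is compact, $C$ projects onto $G$. Hence $C$ defines a continuous homomorphism from $G$ to the compact group $N_K(C\cap K)/(C\cap K)$. It is trivial because $G$ has no compact factors. Thus $G\subset C$, and $f$ depends only on the coordinate in $K$.

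(2) By (1), an invariant function is a function on $K$. It is invariant under $\rho(\Ga)$ and $\chi(A)$, so it is constant.

(3) Let $B$ belong to a countable base of $\bGa\bs\bG$. The set of $x$ with $x\tilde a^{-n}\in B$ for infinitely many $n\ge0$ is $\tilde a$-invariant. By Poincar\'e recurrence it contains almost every point of $B$. By (1) it contains almost every point of $BG$, which is a countable union of translates of $B$.
\end{proof}

\section{Continuity criteria for maps into tame systems}\label{s:riemann}

In this section $Y$ is a tame system of an arbitrary countable group $\Lambda$. Let $L$ be a second countable locally compact group. For a measurable set $E\subset L$, let $\supp E$ be the set of points all of whose neighborhoods meet $E$ in a non-null set.

\begin{defin}
Let $\varphi\in L^0(L,Y)$.
\begin{enumerate}
\item The \emph{essential graph} $\Gr(\varphi)\subset L\times Y$ is the support of the image of Haar measure under $x\mapsto(x,\varphi(x))$. Its fibres $\Gr(\varphi)_x\subset Y$ are nonempty. We call $x$ a \emph{Riemann point} if $\Gr(\varphi)_x$ is a singleton. We call $\varphi$ \emph{Riemann} if almost every point is a Riemann point.
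\item We call $\varphi$ \emph{quasicontinuous} if the following holds for all open sets $B\subset L$ and $O\subset Y$. If $B\cap\varphi^{-1}O$ is non-null, then $\varphi\in O$ almost everywhere on some nonempty open subset of $B$.
\item Given a separated pair $(O_0,O_1)$, we say that $\varphi$ \emph{splits} a set $E$ if both $E\cap\varphi^{-1}O_0$ and $E\cap\varphi^{-1}O_1$ are non-null.
\end{enumerate}
\end{defin}

We record three simple facts.
\begin{itemize}
\item[(R1)] A Riemann map is quasicontinuous. Indeed, $\varphi(x)\in\Gr(\varphi)_x$ for almost every $x$. If $\Gr(\varphi)_x\subset O$, then $\varphi\in O$ almost everywhere near $x$, since $Y\setminus O$ is compact.
\item[(R2)] If $\varphi$ is not Riemann, then $\supp\varphi^{-1}O_0\cap\supp\varphi^{-1}O_1$ is non-null for some separated pair. This holds because $Y$ has a countable base.
\item[(R3)] Splitting a given set is an open condition in $L^0(L,Y)$. So if an element of $\OC(\varphi)$ splits each of finitely many sets, then so does $\ga\varphi$ for some $\ga\in\Lambda$.
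\end{itemize}

Let $D\subset L$ be non-null. A tuple $(x_1,\dots,x_m)$ in $L$ is \emph{$D$-admissible} if $\bigcap_iDx_i^{-1}$ is non-null. Repeating entries does not affect this condition. It is an open condition, since translation is continuous in measure.

\begin{prop}\label{p:line}
Let $L$ be $\R$ or a compact metrizable group, and let $\varphi\in L^0(L,Y)$. If $\OC(\varphi)$ contains every left translate of $\varphi$, then $\varphi$ is Riemann.
\end{prop}

\begin{proof}
Suppose not. By (R2) there is a separated pair such that $D=\supp F_0\cap\supp F_1$ is non-null, where $F_i=\varphi^{-1}O_i$. We construct $\ga_1,\ga_2,\ldots\in\Lambda$ and non-null sets $E_w$, $w\in\{0,1\}^n$, such that
\begin{itemize}
\item $\ga_i\varphi(E_w)\subset O_{w_i}$ for $i\le n$;
\item every tuple in $\prod_{w\in\{0,1\}^n}E_w$ is $D$-admissible.
\end{itemize}
This will contradict Lemma \ref{l:tame}.3. We start with $E_\emptyset=L$.

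Suppose that stage $n$ is done. Pick $x_w\in E_w\cap\supp E_w$ and intersect each $E_w$ with a small neighborhood of $x_w$. We can thus assume that every tuple in $\prod_w(E_w\times E_w)$ is admissible. For measurable $F\subset L$ consider the open set
$$
U_w(F)=\{l\in L: lE_w\cap F\text{ is non-null}\}.
$$
Let $\mu$ be Haar measure. By Fubini's theorem,
$$
\int_L\prod_w\mu(E_w\cap l^{-1}D)\,dl=\int_{\prod E_w}\mu\Bigl(\bigcap_wDy_w^{-1}\Bigr)\,dy>0 .
$$
So the open set $U=\bigcap_wU_w(D)$ is nonempty.

Next, $U_w(D)\subset\cls U_w(F_i)$ for $i=0,1$. To see this, let $l\in U_w(D)$ and let $B$ be an open neighborhood of $l$. For a non-null set of $x\in E_w$ we have $lx\in D\subset\supp F_i$, and then $Bx\cap F_i$ is non-null. By Fubini's theorem $B$ meets $U_w(F_i)$.

So each of the finitely many open sets $U\cap U_w(F_i)$ is dense in $U$, and they have a common point $l$. The translate $\varphi(l\,\cdot)$ splits every $E_w$. By (R3) so does some $\ga_{n+1}\varphi$. Put $E_{wi}=E_w\cap(\ga_{n+1}\varphi)^{-1}O_i$.
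\end{proof}

\begin{prop}\label{p:product}
Let each of $L_1,\dots,L_d$ be $\R$ or a compact metrizable group, and let $F:L_1\times\dots\times L_d\to Y$ be Borel. For $x\in\prod_{l<i}L_l$ and $t\in\prod_{l>i}L_l$ put
$$
\cK_i(x,t)=\OC(F(x,\cdot,t))\subset L^0(L_i,Y).
$$
Suppose that for every $i$ and almost every $(x,t,t')$ the set $\cK_i(x,t)$ is invariant under left translations and equals $\cK_i(x,t')$. Then $F$ is quasicontinuous.
\end{prop}

\begin{proof}
We use induction on $d$, for all $\Lambda$ and $Y$ at once. The case $d=1$ follows from Proposition \ref{p:line} and (R1).

Let $d>1$ and $T=L_2\times\dots\times L_d$. By Proposition \ref{p:line}, $F(\cdot,t)$ is Riemann for almost every $t\in T$. Moreover, for every $m$ and almost every $(x_1,\dots,x_m)\in L_1^m$, the map
\begin{equation}\label{e:tuple}
T\to Y^m,\qquad t\mapsto(F(x_1,t),\dots,F(x_m,t)),
\end{equation}
is quasicontinuous. Indeed, it satisfies the hypothesis for the tame $\Lambda^m$-system $Y^m$, because orbit closures under $\Lambda^m$ are products of orbit closures under $\Lambda$.

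Suppose that quasicontinuity of $F$ fails for an open box $B\times B'\subset L_1\times T$ and an open set $O\subset Y$. Choose a separated pair such that $O_1\supset Y\setminus O$ and $(B\times B')\cap F^{-1}O_0$ is non-null. Then
\begin{equation}\label{e:dense}
F^{-1}O_1\text{ meets every nonempty open subset of }B\times B'\text{ in a non-null set.}
\end{equation}
Almost all $F(\cdot,t)$ are quasicontinuous and $L_1$ has a countable base. Hence there are a nonempty open set $I\subset B$ and a non-null set $C\subset B'$ such that $F\in O_0$ almost everywhere on $I\times C$.

\smallskip
\textbf{Claim.} \emph{If $I_1,\dots,I_m\subset I$ are nonempty and open, then for a non-null set of $t$ the map $F(\cdot,t)$ splits every $I_l$.}
\smallskip

For almost every tuple in $\prod I_l$, the map \eqref{e:tuple} sends almost all of $C$ into $O_0^m$. So it sends almost all of some nonempty basic open set $B''\subset B'$ into $O_0^m$. One set $B''$ serves for a non-null set of tuples. Thus there are non-null sets $E_l\subset I_l$ such that $F\in O_0$ almost everywhere on $E_l\times B''$.

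Now apply \eqref{e:dense} to $I_1\times B''$ and use the quasicontinuity of almost all $F(x,\cdot)$. After replacing $B''$ by a smaller nonempty basic open set, we find a non-null set $E_1'\subset I_1$ such that $F\in O_1$ almost everywhere on $E_1'\times B''$. Do the same for $I_2,\dots,I_m$ in turn. Almost every $t$ in the final set $B''$ is as claimed.

\smallskip
By hypothesis there is a Riemann map $\varphi=F(\cdot,t_0)$ such that almost all $F(\cdot,t)$ lie in $\OC(\varphi)$. By the Claim and (R3), given nonempty open sets $I_1,\dots,I_m\subset I$, some $\ga\varphi$ splits all of them. The map $\ga\varphi$ is Riemann. So each $I_l$ contains nonempty open sets $I_{l0}$ and $I_{l1}$ such that $\ga\varphi\in O_i$ almost everywhere on $I_{li}$. Starting from $I$ and iterating, we obtain a sequence forbidden by Lemma \ref{l:tame}.3.
\end{proof}

\section{A measurable model}\label{s:model}

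In this section $X$ is a tame $\Ga_0$-system. By Furstenberg's lemma \cite[Proposition 4.3.9]{Zi} there is a measurable $\Ga$-map $G/P\to\Prob(X)$. We view it as a Borel map $\beta$ on a conull $\Ga\times P$-invariant subset of $G$, on which $\beta(\ga gp)=\ga\beta(g)$.

\subsection{A compact group extension}

By ergodicity $\OC(\beta(g))$ is almost everywhere equal to a fixed system $Y\subset\Prob(X)$. Choose $m\in Y$ with $\OC(m)=Y$, and put
$$
B=\OC(\id_X)\subset L^0((X,m),X),\qquad \pi:B\to Y,\quad \pi(z)=z_*m .
$$
By Lemma \ref{l:tame}, $B$ is a tame system. The map $\pi$ is a factor map.

\begin{lem}\label{l:bundle}
The set $K=\pi^{-1}(m)$ is a compact group under composition. It acts continuously on $B$ from the right, commuting with $\Ga$. If $\OC(y)=Y$, then $K$ acts simply transitively on $\pi^{-1}(y)$.
\end{lem}

\begin{proof}
Use the metric $\int d(z,z')\,dm$. An element $k\in K$ preserves $m$, so $z\mapsto zk=z\circ k$ is an isometry which commutes with $\Ga$ and with $\pi$. It sends $\id_X$ into $B$. Hence it maps $B$ into $B$ and $K$ into $K$. An isometry of a compact metric space into itself is onto, so $Kk=K$ and $\OC(k)=Bk=B$. The map $(z,k)\mapsto zk$ is continuous, by Lusin's theorem. It follows that $K$ is a compact group.

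Let $\OC(y)=Y$ and $\pi(z)=y$. Then $\OC(z)$ meets $K$, so it contains $\id_X$. Choose $\ga_n$ with $\ga_nz\to\id_X$, converging pointwise on $X$ to a Borel map $r$. Then $r\circ z=\id_X$ holds $m$-almost everywhere. So $zk=zk'$ implies $k=k'$. Also $z\circ r=\id_X$ holds $y$-almost everywhere. If $\pi(z')=y$, then $k=r\circ z'=\lim\ga_nz'$ lies in $B$ and $\pi(k)=r_*y=m$. Finally $zk=z\circ r\circ z'=z'$.
\end{proof}

Using a Borel section of $\pi$ and a fundamental domain for $\Ga$, choose a Borel $\Ga$-map $\sigma:G\to B$ with $\pi\sigma=\beta$. The equation
$$
\sigma(gp)=\sigma(g)\,c(g,p)
$$
defines a cocycle $c:\Ga\bs G\times P\to K$.

\subsection{Translates of the cocycle}

\begin{lem}\label{l:cohom}
Let $q:K\to K'$ be a continuous homomorphism onto a Lie group. Let $\al$ be a simple root, $a=a_\al$ and $l\in L_\al$. Then there is a measurable map $b:\Ga\bs G\to K'$ such that
$$
b(x)\,q(c(xl,a))=q(c(x,a))\,b(xa)\quad\text{for almost every }x .
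$$
\end{lem}

\begin{proof}
Write $L=L_\al$ and $c_l(x)=q(c(xl,a))$. We have to show that $c_l$ is cohomologous to $c_e$ over the transformation $x\mapsto xa$.

{\bf 1.} Define $\varphi_g\in L^0(L,Y)$ by $\varphi_g(l)=\beta(gl)$. Since $a\in P$ centralizes $L$, we have $\varphi_{\ga ga}=\ga\varphi_g$. By the ergodicity of $a$, the set $\OC(\varphi_g)$ is almost everywhere constant. Fix a typical $g_0$ and put $\psi(l)=\sigma(g_0l)$. The compact set $\OC(\psi)\subset L^0(L,B)$ projects onto $\OC(\varphi_{g_0})$.

By Lemma \ref{l:bundle}, for almost every $g$ the group $L^0(L,K)$ acts simply transitively on the lifts of $\varphi_g$ to $L^0(L,B)$. Its orbit maps are homeomorphisms, as one sees by passing to almost everywhere convergent subsequences. Hence
$$
C=\{d\in L^0(L,K):\psi d\in\OC(\psi)\}
$$
is compact. Since $\OC(\psi)C\subset\OC(\psi)$, it is a subsemigroup, and therefore a compact group.

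Suppose that $g$ is typical and that $\tau,\tau d\in\OC(\psi)$ both lift $\varphi_g$. Then $d\in C$. Indeed, choose $\ga_n$ such that $\ga_n\varphi_g\to\varphi_{g_0}$ and $\ga_n\tau$ converges. The limit is $\psi d_0$ with $d_0\in C$, and $\psi d_0d=\lim\ga_n\tau d\in\OC(\psi)$.

Choose a Borel $\Ga$-map $g\mapsto\tau_g\in\OC(\psi)$ such that $\tau_g$ lifts $\varphi_g$. Then $\tau_{ga}=\tau_g\,\delta(g)$ with a measurable map $\delta:\Ga\bs G\to C$. Write $\tau_g(l)=\sigma(gl)b_l(g)$, where $b_l:\Ga\bs G\to K$. We obtain
\begin{equation}\label{e:cohom}
c(xl,a)\,b_l(xa)=b_l(x)\,\delta(x)(l)\quad\text{for almost every }(x,l).
\end{equation}

{\bf 2.} Choose a Borel map $\eta:C\times L\to K'$ such that $\eta(d,\cdot)$ represents $q\circ d$ for each $d$. By Fubini's theorem, for almost every $l$ the map $\eta(\cdot,l)$ is multiplicative almost everywhere. So it agrees almost everywhere with a continuous homomorphism $\eta_l:C\to K'$ \cite[Appendix B]{Zi}. The element $\eta_l(d)$ is the essential value of $d'\mapsto\eta(dd',l)\eta(d',l)^{-1}$. Hence it is measurable in $(d,l)$, and for every $d$ it equals $q(d(l))$ for almost every $l$. By \eqref{e:cohom}, $c_l$ is cohomologous to $\eta_l\circ\delta$ for almost every $l$.

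There are only countably many continuous homomorphisms $C\to K'$ up to conjugacy. Indeed, they form a separable space in the uniform metric, and it is well known that sufficiently close homomorphisms $\eta',\eta''$ are conjugate. (Embed $K'$ in a unitary group. The point of $K'$ nearest to $\int_C\eta'(d)\eta''(d)^{-1}$ intertwines them.)

So there is a non-null measurable set $L'\subset L$ such that the cocycles $c_l$, $l\in L'$, are all cohomologous. Since $L$ commutes with $a$, the set of $l$ for which $c_l$ is cohomologous to $c_e$ is a subgroup, and it contains $L'^{-1}L'$. By Steinhaus' theorem it is open. As $L$ is connected, it is all of $L$.
\end{proof}

\subsection{Extending the cocycle}

Let $\cG=L^0(\Ga\bs G,K)$, and let $\wh G=\cG\rtimes G$ be the Polish group with the product
$$
(b,g)(b',g')=(b\cdot b'(\,\cdot\,g),\,gg').
$$
The cocycle identity says that $p\mapsto\hat p=(c(\cdot,p),p)$ is a homomorphism $P\to\wh G$. It is Borel, hence continuous.

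\begin{prop}\label{p:lift}
There is a unique continuous homomorphic section $\theta:G\to\wh G$ such that $\theta(n)=\hat n$ for $n\in N$ and $\hat a\theta(g)\hat a^{-1}=\theta(aga^{-1})$ for $a\in A$, $g\in G$.
\end{prop}

\begin{proof}
The group $K$ is the inverse limit of a sequence of Lie quotients. It suffices to treat the image of $c$ in each of them, since by uniqueness the resulting sections are compatible. So we assume that $K$ is a Lie group and that $c$ satisfies the conclusion of Lemma \ref{l:cohom}. This conclusion says that the centralizer $C_\al$ of $\hat a_\al$ in $\wh G$ projects onto a group containing $L_\al$.

Fix a bi-invariant metric $d$ on $K$. The length $|b|=\int d(b(x),e)\,dx$ defines the topology of $\cG$ and is invariant under conjugation by $\wh G$. We begin with two observations.

(a) \emph{If a subgroup $F<P$ is ergodic on $\Ga\bs G$, then the centralizer of $\wh F$ in $\cG$ is a compact Lie group.} For $b,b'$ in this centralizer, $d(b(x),b'(x))$ is $F$-invariant, hence constant. Evaluation at a typical point is therefore an isometric homomorphism from a countable dense subgroup into $K$. It extends to an isomorphism of the centralizer onto a closed subgroup of $K$.

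(b) \emph{For $a\in A$, the elements contracted by $\hat a$ form a subgroup which meets $\cG$ trivially. It commutes with every compact subgroup of $\cG$ normalized by $\hat a$.} The first assertion follows from the invariance of the length. Let $h$ be contracted and let $b$ lie in such a compact subgroup. Then $[h,b]\in\cG$ and
$$
|[h,b]|=|[\hat a^nh\hat a^{-n},\hat a^nb\hat a^{-n}]|\to0 .
$$

Uniqueness follows from (b) and (G1), since $\theta(v)$ is contracted by $\hat a_0$ for $v\in V$.

Let $D$ be the centralizer of $\wh N$ in $\cG$, and let $D_\al=C_\al\cap\cG$. By (a) these are compact Lie groups. The group $\wh P$ normalizes $D$, and $\wh A$ normalizes $D_\al$. By (b), $D_\al\subset D$.

{\bf 1.} Let $\wh V$ be the group of elements contracted by $\hat a_0$. It projects injectively into $V$. We show that it projects onto $V$. Let $s\in C_\al$ lie over $s_\al$, and put $a'=s_\al^{-1}a_0s_\al\in A$. Then $s^{-1}\hat a_0^ns=\hat a'^{\,n}d_n$ with $d_n\in D_\al$. Let $u\in U_\al$. Then $d_n$ commutes with $\hat u$, and $a'$ contracts $u$. Hence
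$$
\hat a_0^n\,(s\hat us^{-1})\,\hat a_0^{-n}=s\,(\hat a'^{\,n}\hat u\hat a'^{\,-n})\,s^{-1}\to e .
$$
So the image of $\wh V$ contains every $U_{-\al}$, and it equals $V$ by (G1).

Since $\wh V$ is a Borel set, the inverse isomorphism $v\mapsto\hat v$ is Borel, hence continuous. It is equivariant for conjugation by $A$. Consequently $\wh U_{-\al}\subset C_\al$. Also, by (b) and (G2), $\wh V^\al$ is exactly the group of elements contracted by $\hat a_\al$. In particular $C_\al$ normalizes $\wh V^\al$.

{\bf 2.} Let $\Theta$ be the group generated by $\wh N$ and $\wh V$. It projects onto $G$, and by (b) it commutes with $D$. We show that $\Theta\cap\cG\subset D$.

Let $h\in C_\al$ have image $\bar h\in G$, and let $v\in V$ satisfy $\bar hv\in VP$. We claim that
\begin{equation}\label{e:cell}
h\hat v\in\wh VD\wh P .
\end{equation}
Write $v=v'u$ with $v'\in V^\al$ and $u\in U_{-\al}$. Then $h\hat v=(h\hat v'h^{-1})\,h\hat u$, and the first factor lies in $\wh V^\al$. The element $\bar hu$ lies in $VP$ and commutes with $a_\al$. By the uniqueness in (G3), $\bar hu=u_1p$, where $u_1\in U_{-\al}$ and $p\in P$ commutes with $a_\al$. Thus $\hat u_1^{-1}h\hat u\hat p^{-1}\in D_\al\subset D$. This proves \eqref{e:cell}.

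On the open dense set $VP/P\subset G/P$ define $\zeta(vP)=\hat vD\wh P\in\wh G/D\wh P$. By \eqref{e:cell}, for $h\in C_\al$ we have $h\zeta(\xi)=\zeta(\bar h\xi)$ for all $\xi$ in an open dense set. The elements $h$ with this property form a group. It contains all $\wh U_{\pm\al}$, hence it contains $\Theta$. If $h\in\Theta\cap\cG$, we get $\hat v^{-1}h\hat v\in D\wh P\cap\cG=D$ for some $v$. Therefore $h\in D$.

{\bf 3.} Thus $\Theta D/D\to G$ is a continuous bijective homomorphism. Its domain is a $\sigma$-compact subgroup of the Polish group $N_{\wh G}(D)/D$. So its inverse is Borel, hence continuous. As an extension of a Lie group by a compact Lie group, $\Theta D$ is a Lie group \cite{Iw}.

The group $\Theta$ is generated by one-parameter subgroups, so it is a connected Lie subgroup of $\Theta D$. By Step 2 it is a central extension of $G$. Since $\g$ is semisimple, the corresponding central extension of Lie algebras has a unique splitting. Since $G$ is simply connected, the splitting integrates to a section $\theta$. The group $\wh A$ normalizes $\Theta$, so the uniqueness of the splitting gives $\hat a\theta(g)\hat a^{-1}=\theta(aga^{-1})$. For $n\in N$, both $\theta(n)$ and $\hat n$ are then contracted by $\hat a_0^{-1}$. They are equal by (b).
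\end{proof}

\begin{thm}\label{t:model}
Let $X$ be a tame $\Ga_0$-system. There are a datum and a measurable map $\Phi:\bG\to X$ such that
\begin{equation}\label{e:equiv}
\Phi(\ga ys)=\ga\Phi(y)\qquad(\ga\in\Ga,\ s\in S).
\end{equation}
\end{thm}

\begin{proof}
Write $\theta(g)=(b_g,g)$, so that $b_{gh}(x)=b_g(x)b_h(xg)$. Choose a jointly measurable version and a typical $x_0\in G$, and define $t:G\to K$ by $t(x_0g)=b_g(x_0)$. Then $b_h(x)=t(x)^{-1}t(xh)$ for almost every $(x,h)$. By continuity in measure this holds for every $h$ and almost every $x$.

For $\ga\in\Ga$ the function $t(\ga x)t(x)^{-1}$ is invariant under right translations. So it is a constant $\rho(\ga)$, and $\rho$ is a homomorphism.

For $a\in A$ the element $e_a=\hat a\theta(a)^{-1}\in\cG$ commutes with $\theta(G)$. This means that $t(x)e_a(x)t(x)^{-1}$ is a constant $\chi(a)$. It commutes with $\rho(\Ga)$, because $e_a$ is $\Ga$-invariant. We obtain
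$$
c(x,an)=t(x)^{-1}\chi(a)\,t(xan),
$$
and $\chi$ is a continuous homomorphism.

Let $K_1=\cls(\rho(\Ga)\chi(A))$. Then $(K_1,\rho,\chi)$ is a datum, and the map
$$
\Psi:G\times K_1\to B,\qquad\Psi(g,k)=\sigma(g)\,t(g)^{-1}k,
$$
satisfies \eqref{e:equiv}. Since $B\subset L^0((X,m),X)$, we can represent $\Psi$ by a measurable map $(G\times K_1)\times X\to X$. Fix an $m$-typical point of $X$ in the last variable. The resulting map $\Phi$ satisfies \eqref{e:equiv} for all $\ga$ and for all $s$ in a countable dense subgroup of $S$. By continuity in measure it does so for all $s\in S$.
\end{proof}

\section{Regularity of equivariant maps}\label{s:regular}

\begin{thm}\label{t:riemann}
Let $X$ be a tame $\Ga_0$-system and let $(K,\rho,\chi)$ be a datum. Every measurable map $\Phi:\bG\to X$ which satisfies \eqref{e:equiv} is Riemann.
\end{thm}

\begin{proof}
We take $\Phi$ to be Borel.

{\bf 1.} We first show that $\Phi$ is quasicontinuous.

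Let $\mathcal V\subset\g$ be the union of the sets $\Ad(G)\g_\delta$, where $\delta$ runs over the highest restricted roots of the simple factors. The span of $\mathcal V$ is an ideal which meets every factor, so it is $\g$.

Every $v\in\mathcal V$ is centralized by an element of $S$ which is conjugate to some $\tilde a$ with $a\ne e$. Indeed, $P$ normalizes $\g_\delta$, so by (G3) we have $v\in\Ad(n)\g_{w\delta}$ for some $n\in N$ and $w\in M'$. As the rank is at least two, there is $a\ne e$ with $(w\delta)(\log a)=0$. The element $n\tilde an^{-1}$ is as required.

For $v\in\mathcal V$ and $y\in\bG$ put
$$
\cK_v(y)=\OC\bigl(t\mapsto\Phi(y\exp tv)\bigr)\subset L^0(\R,X).
$$
This Borel function of $y$ is left $\bGa$-invariant and right $n\tilde an^{-1}$-invariant. By Lemma \ref{l:erg}.1, $\cK_v(g,k)$ depends only on $k$, up to a null set. Since $\cK_v(y\exp t_0v)$ is the translate of $\cK_v(y)$ by $t_0$, the set $\cK_v(y)$ is translation invariant for almost every $y$.

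Similarly, the set $\OC(k\mapsto\Phi(yk))\subset L^0(K,X)$ is a left $\bGa$-invariant and right $\tilde A$-invariant function of $y$. By Lemma \ref{l:erg}.2 it is almost everywhere constant, and hence translation invariant. So $\OC(\Phi(g,\cdot))$ is one and the same translation invariant set for almost every $g\in G$.

Choose a basis $v_1,\dots,v_d\in\mathcal V$ of $\g$. For $g_0\in G$ define
$$
F_{g_0}(k,t_1,\dots,t_d)=\Phi\bigl(g_0\exp(t_dv_d)\cdots\exp(t_1v_1),\,k\bigr).
$$
We check the hypothesis of Proposition \ref{p:product}, with the variables in this order, for almost every $g_0$. For the variable $k$ it follows from the last paragraph. For the variable $t_i$ put
$$
h=\exp(t_{i-1}v_{i-1})\cdots\exp(t_1v_1),\qquad g'=\exp(t_dv_d)\cdots\exp(t_{i+1}v_{i+1}).
$$
The orbit closure of the section in the variable $t_i$ is $\cK_v(g_0g'h,k)$, where $v=\Ad(h^{-1})v_i\in\mathcal V$. The vector $v$ depends only on $t_1,\dots,t_{i-1}$. Fix these variables and two choices of $t_{i+1},\dots,t_d$. Then the required condition holds for almost every $(g_0,k)$. The condition is Borel in all the variables, so Fubini's theorem completes the check.

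Thus $F_{g_0}$ is quasicontinuous for almost every $g_0$. The variables $t_i$ are smooth coordinates on a neighborhood $U$ of $e$ in $G$. So $\Phi$ is quasicontinuous on $g_0U\times K$ for almost every $g_0$. Countably many of these sets cover $\bG$, and $\Phi$ is quasicontinuous.

{\bf 2.} Suppose that $\Phi$ is not Riemann. By (R2) there is a separated pair such that
$$
D=\supp\Phi^{-1}O_0\cap\supp\Phi^{-1}O_1
$$
is non-null. We have $DS=D$. Let $F_i$ be the largest open subset of $\bG$ on which $\Phi\in O_i$ almost everywhere. By Step 1, $D\subset\cls F_0\cap\cls F_1$.

\smallskip
\textbf{Claim.} \emph{Let $y_1,\dots,y_m\in\cC$ be such that $(j(y_1),\dots,j(y_m))$ is $D$-admissible. Then for almost every $h\in\bG$ there is $\ga\in\Ga$ with $\ga hy_i\in D$ for all $i$.}
\smallskip

Write $y_i=u_ij_is_i$ with $u_i\in V$, $j_i=j(y_i)$ and $s_i\in S$. Put $\Omega=\bigcap_iDy_i^{-1}$ and $\Omega_\infty=\bigcap_iDj_i^{-1}$. Then
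$$
\Omega\,\tilde a_0^{-n}=\bigcap_iDj_i^{-1}\,(a_0^nu_i^{-1}a_0^{-n}),
$$
and these sets converge to $\Omega_\infty$ locally in measure. Let $\nu(E)$ denote the normalized measure of the image of $E$ in $\bGa\bs\bG$. The set $\Omega_\infty$ is non-null and right $\tilde A$-invariant, so $\nu(\Omega_\infty)=1$ by Lemma \ref{l:erg}.2. Pass to a subsequence along which the indicator functions converge almost everywhere. Fatou's lemma gives
$$
\nu(\Omega)=\liminf_n\nu(\Omega\tilde a_0^{-n})\ge\nu(\Omega_\infty)=1 .
$$
So $\bGa\Omega$ is conull, which is the Claim.

\smallskip
We now construct $\ga_1,\ga_2,\ldots\in\Ga$ and points $y_w\in\cC$, $w\in\{0,1\}^n$, such that $\ga_iy_w\in F_{w_i}$ for $i\le n$ and the tuple $(j(y_w))_w$ is $D$-admissible. Start with $y_\emptyset=e$. Given stage $n$, the Claim provides $h$ as close to $e$ as we wish, and $\ga_{n+1}$, such that $\ga_{n+1}hy_w\in D$ for all $w$. Arbitrarily close to $hy_w$ there are points $y_{w0},y_{w1}$ with $\ga_{n+1}y_{wi}\in F_i$. The remaining requirements are open, and admissibility is not affected by repetitions. So they hold when the approximations are good enough.

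All the open sets $\bigcap_{i\le n}\ga_i^{-1}F_{w_i}$ are therefore nonempty. The map $\Phi$ sends almost every point of such a set into $\bigcap_{i\le n}\ga_i^{-1}O_{w_i}$. This contradicts Lemma \ref{l:tame}.3.
\end{proof}

\section{A structure theorem for minimal tame systems}\label{s:structure}

\subsection{Closed invariant relations}

Fix a datum. The group $\bG$ acts diagonally on $\bG\times\bG$ from the left.

\begin{lem}\label{l:degen}
Let $R\subset\bG\times\bG$ be closed, left $\bGa$-invariant and right $S\times S$-invariant. Let $(y,y')\in R$ and let $\al$ be a simple root. Then for almost every $g\in\bG$ the set $R$ contains the $G$-orbit of $g^{-1}(r_\al(gy),r_\al(gy'))$.
\end{lem}

\begin{proof}
Put $a=a_\al$. For almost every $g$ we have $gy,gy'\in\cC$, and the point $\bGa g^{-1}$ satisfies Lemma \ref{l:erg}.3. Given $h\in G$, choose $\ga_n\in\bGa$ and $k_n\to\infty$ with $\ga_ng^{-1}\tilde a^{-k_n}\to g^{-1}h$. Write $gy=v'r_\al(gy)s$ with $v'\in V^\al$ and $s\in S$. Since $\tilde a$ commutes with $r_\al(gy)$,
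$$
\ga_n\,y\,s^{-1}\tilde a^{-k_n}=(\ga_ng^{-1}\tilde a^{-k_n})(a^{k_n}v'a^{-k_n})\,r_\al(gy)\to g^{-1}h\,r_\al(gy).
$$
The same computation applies to $y'$, with the same $\ga_n$ and $k_n$. As $G$ is normal in $\bG$, the lemma follows.
\end{proof}

Now let $\Phi:\bG\to X$ be as in Theorem \ref{t:riemann}, and put
$$
H=\{h\in\bG:\Phi(\,\cdot\,h)=\Phi\},\qquad R=\{(y,y'):\Gr(\Phi)_y\cap\Gr(\Phi)_{y'}\ne\emptyset\}.
$$
The group $H$ is closed and contains $S$. It contains $\bZ$, which is central and acts trivially on $X$. The set $R$ is closed, left $\bGa$-invariant and right $H\times H$-invariant.

We change $\Phi$ on a null set so that $\Gr(\Phi)_y=\{\Phi(y)\}$ at every Riemann point $y$. If $(y,y')\in R$ and both are Riemann points, then $\Phi(y)=\Phi(y')$.

\begin{lem}\label{l:orbit}
If $R$ contains the $G$-orbit of $(y,y')$, then $yH=y'H$.
\end{lem}

\begin{proof}
Multiplying $y$ and $y'$ on the right by elements of $S$, we may assume that $y'=yw$ with $w\in M'\times K$. We use induction on the length of $w$ in the Weyl group.

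Let $K_\rho=\cls\rho(\Ga)$ and $T=\cls\chi(A)$, so that $K=K_\rho T$. Since $R$ is closed and $\bGa$-invariant, $(x,xw)\in R$ for all $x$ in the coset $\Sigma=(G\times K_\rho)y$. Note that $\Sigma G=\Sigma$. For $a\in A$ and $a'=w^{-1}aw$ we get
$$
\bigl(x\chi(a)^{-1},\,xw\chi(a')^{-1}\bigr)=\bigl(xa^{-1}\tilde a,\,xa^{-1}w\tilde a'\bigr)\in R .
$$
So $(xt,xwt')\in R$ for all $x\in\Sigma$ and all $(t,t')$ in the compact group
$$
T_w=\cls\{(\chi(a),\chi(w^{-1}aw)):a\in A\}.
$$
This group projects onto $T$ in both coordinates. Hence each of the maps $xt$ and $xwt'$ sends the Haar measure class of $\Sigma\times T_w$ to that of $\bG$. By Theorem \ref{t:riemann},
\begin{equation}\label{e:sym}
\Phi(xt)=\Phi(xwt')\quad\text{for almost every }(x,(t,t'))\in\Sigma\times T_w .
\end{equation}

If $w\in J$, then $t=t'$, and \eqref{e:sym} says that $w\in H$. Otherwise let $n\in N$ and $n'=wnw^{-1}$. Applying \eqref{e:sym} to $xn'$ and to $x$, we get almost everywhere
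$$
\Phi(xtn')=\Phi(xn'wt')=\Phi(xwt'n)=\Phi(xwt')=\Phi(xt).
$$
Thus $wNw^{-1}\subset H$. Take $\al$ as in (G4). Then $U_{-\al}\subset H$, so $s_\al\in H$. Replacing $y$ by $ys_\al^{-1}$ preserves the hypothesis and replaces $w$ by the shorter element $s_\al w$.
\end{proof}

\begin{prop}\label{p:inj}
If $(y,y')\in R$, then $yH=y'H$.
\end{prop}

\begin{proof}
Let $H_1$ be the set of $h\in\bG$ such that $r_\al(gh)H=r_\al(g)H$ for every simple root $\al$ and almost every $g$. It is a subgroup containing $S$. By Lemmas \ref{l:degen} and \ref{l:orbit} it contains $y^{-1}y'$. So it suffices to prove that $H_1\subset H$.

Suppose that $h\in H_1$ lies in $J$ or in $U_{-\al}$. The map $r_\al$ is continuous on $\cC$, and $r_\al(h)=h$. Letting $g\to e$ through a conull set, we get $h\in H$.

An arbitrary element of $H_1$ lies in $SwS$ for some $w\in H_1\cap(M'\times K)$. If $w\in J$, then $w\in H$. Otherwise take $\al$ as in (G4). We have $U_{-\al}\subset wNw^{-1}\subset H_1$, and hence $U_{-\al}\subset H$. Therefore $s_\al\in H\cap H_1$. By induction on the length, $s_\al w\in H$, and so $w\in H$.
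\end{proof}

\subsection{The main theorem}

A factor map $\pi:X\to W$ onto a standard system is a \emph{regular almost one-to-one extension} if $\pi^{-1}(\omega)$ is a single point for almost every $\omega\in W$, and the points $x$ with $\pi^{-1}(\pi x)=\{x\}$ form a residual subset of $X$.

\begin{thm}\label{t:main}
Let $G_0$ be a connected semisimple Lie group with finite center, no compact factors and real rank at least two. Let $\Ga_0$ be an irreducible lattice in $G_0$.
\begin{enumerate}
\item Every minimal tame metrizable $\Ga_0$-system is a regular almost one-to-one extension of a standard system.
\item Every standard system is minimal and tame.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $X$ be minimal and tame. Take $\Phi$ from Theorem \ref{t:model}, and let $H$ be as above. Then $W=\bG/H$ is a standard system. The set $\Gr(\Phi)$ descends to a closed $\Ga$-invariant set $X'\subset W\times X$ which projects onto $W$. The projection $X'\to X$ is onto by minimality, and it is injective by Proposition \ref{p:inj}. So it is an isomorphism, and we obtain a factor map $\pi:X\to W$ with
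$$
\pi^{-1}(yH)=\Gr(\Phi)_y .
$$
By Theorem \ref{t:riemann} almost every fibre is a single point. The set of $x$ with $\pi^{-1}(\pi x)=\{x\}$ is a nonempty invariant $G_\delta$ set, so it is residual.

(2) Let $W=\bG/H$ be standard, and let $F\subset\bG$ be the preimage of a subsystem. By Lemma \ref{l:degen}, applied to $F\times F$, the set $F$ contains a coset $Gy$. So it contains the dense set $\bGa Gy\tilde A$. Hence $W$ is minimal.

We turn to tameness. For $g\in G$ and $x\in K_G$ write $gx\in\kappa(g,x)a(g,x)N$ according to the Iwasawa decomposition. For $z\in Z$ we have
\begin{equation}\label{e:action}
\ga\,(x,k)H=\bigl(z^{-1}\kappa(\ga,x),\ \rho(z)^{-1}\rho(\ga)\,k\,\chi(a(\ga,x))\bigr)H .
\end{equation}

By Chevalley's theorem, the unipotent algebraic group $\Ad N$ is the stabilizer in $\Ad G$ of a vector in a finite-dimensional real representation $E$. Let $e_1,\dots,e_r$ be the components of this vector in the weight spaces of $A$, with weights $\lambda_i$. They are fixed by $N$, and their common stabilizer in $\Ad G$ is $\Ad N$. So the $\lambda_i$ span the dual of the Lie algebra of $A$, and $x\mapsto(xe_i)_i$ embeds the compact group $\Ad K_G$ in $E^r$. Fix a $K_G$-invariant norm on $E$, and note that
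\begin{equation}\label{e:weights}
g\,xe_i=\exp\bigl(\lambda_i(\log a(g,x))\bigr)\,\kappa(g,x)e_i .
\end{equation}

Let $(\ga_n)$ be a sequence in $\Ga$. Divide the operators $\ga_n$ by their norms and pass to a convergent subsequence. Repeat this on the kernel of the limit, and so on. We obtain a flag $E=E_0\supset\dots\supset E_s=0$ and numbers $c_{n,l}>0$ such that $\ga_n/c_{n,l}$ converges on $E_l$ to a linear map with kernel $E_{l+1}$.

Partition $\Ad K_G$ according to the sets $E_l\setminus E_{l+1}$ in which the vectors $xe_i$ lie. There are finitely many pieces, and they are semialgebraic. By \eqref{e:weights}, for $x,x'$ in one piece, both $\Ad\kappa(\ga_n,x)$ and $a(\ga_n,x)a(\ga_n,x')^{-1}$ converge, uniformly on compact sets.

The preimages of the pieces in $K_G$ have countably many path components. Let $\Pi$ be one of them and let $x_0\in\Pi$. Since $K_G/Z$ is compact, there are $z_n\in Z$ such that, along a subsequence, $z_n^{-1}\kappa(\ga_n,x_0)$, $\rho(z_n)$, $\rho(\ga_n)$ and $\chi(a(\ga_n,x_0))$ all converge. By lifting paths from $\Ad K_G$ to $K_G$, we see that $z_n^{-1}\kappa(\ga_n,x)$ converges for every $x\in\Pi$. So does $\chi(a(\ga_n,x))$. By \eqref{e:action}, $\ga_n(x,k)H$ converges for all $x\in\Pi$ and $k\in K$. A diagonal argument over the components gives a subsequence which converges pointwise on $W$.
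\end{proof}

\section{Some consequences}\label{s:cons}

\subsection{Proximal and affine systems}

\begin{cor}\label{c:prox}
Every minimal proximal tame $\Ga_0$-system is a regular almost one-to-one extension of $G/Q$ for some parabolic subgroup $Q$.
\end{cor}

\begin{proof}
The standard factor $W=\bG/H$ is proximal. For $j\in J$ the stabilizer of the pair $(H,jH)$ contains the cocompact group $S\bZ$. So the $\bG$-orbit of this pair is compact. By proximality it meets the diagonal, and hence $j\in H$. Thus $H\supset P\times K$, and $H=Q\times K$ with $Q\supset P$.
\end{proof}

It is noted at the end of \cite{GM} that every compact affine system of $\SL_n(\R)$ contains a flag manifold or a fixed point. For lattices we obtain the following counterpart.

\begin{cor}
Let $\Ga_0$ act by linear isometries on a separable Banach space $E$ which does not contain $l_1$. Let $C\subset E^*$ be a nonempty invariant weak$^*$ compact convex set. Then $C$ contains a fixed point, or a regular almost one-to-one extension of $G/Q$ for a proper parabolic subgroup $Q$.
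\end{cor}

\begin{proof}
The system $C$ is metrizable and tame \cite{GM-rose}. Like every compact affine system, it contains a minimal strongly proximal subsystem \cite[Chapter III]{Gl76}. Apply Corollary \ref{c:prox} to it. If $Q=G$, this subsystem is a point.
\end{proof}

\subsection{Symbolic systems}

Many tame subshifts are constructed in \cite[Sections 6 and 7]{GM} by coding an action with a finite partition. For higher rank lattices every minimal tame subshift is a coding of a standard system.

\begin{cor}
Let $X\subset\{0,\dots,d\}^{\Ga_0}$ be a minimal tame subshift. Then there is a standard system $W$, covered by closed sets $D_0,\dots,D_d$ with null boundaries and disjoint interiors, which has the following property. For almost every $\omega\in W$, each point $\ga\omega$ lies in exactly one set $D_{i(\ga)}$, and $X$ is the orbit closure of the coding $\ga\mapsto i(\ga)$.
\end{cor}

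\begin{proof}
Let $\pi:X\to W$ be given by Theorem \ref{t:main}, and put $D_i=\pi(\{x:x(e)=i\})$. The intersections $D_i\cap D_l$, $i\ne l$, are null, and they cover the boundaries. If $\pi^{-1}(\omega)=\{x\}$, then the coding of $\omega$ is $x$.
\end{proof}

\subsection{The universal minimal tame system}

Let $W_{\mathrm u}=\bG/S\bZ$ be defined as in Definition \ref{d:standard}, with $K$ the product of the Bohr compactifications of $\Ga$ and $A$, and with the canonical maps $\rho$ and $\chi$. This space is not metrizable. Every standard system is a factor of it. Recall that an extension of minimal systems is \emph{highly proximal} if every nonempty open set contains a whole fibre. The next theorem is the analogue of the description of $M_t$ for abelian groups in \cite[Theorem 8.4]{GM}.

\begin{thm}\label{t:universal}
The universal minimal tame system $M_t(\Ga_0)$ is a highly proximal extension of $W_{\mathrm u}$.
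\end{thm}

\begin{proof}
The system $W_{\mathrm u}$ is an inverse limit of standard systems, so it is minimal and tame. Let $\pi:M_t(\Ga_0)\to W_{\mathrm u}$ be a factor map.

The group $J$ acts on $W_{\mathrm u}$ from the right by automorphisms, transitively on each fibre of $W_{\mathrm u}\to G/P$. The action of $\Ga_0$ on $G/P$ is proximal \cite{Gl76,Ma}. So every minimal subset of $W_{\mathrm u}\times W_{\mathrm u}$ lies over the diagonal of $G/P\times G/P$, and it is therefore the graph of an element of $J$.

Let $O\subset M_t(\Ga_0)$ be open and nonempty. Since $\Ga_0$ is countable, there are a metrizable factor $f:M_t(\Ga_0)\to X$ and a nonempty open set $O'\subset X$ with $f^{-1}O'\subset O$. Let $\pi_X:X\to W$ be given by Theorem \ref{t:main}. Then $O'$ contains a fibre of $\pi_X$.

The image of $(\pi,\pi_Xf)$ is a minimal subset of $W_{\mathrm u}\times W$. It is the image of a minimal subset of $W_{\mathrm u}\times W_{\mathrm u}$, so it is the graph of a map $W_{\mathrm u}\to W$. Thus $\pi_Xf$ factors through $\pi$, and $O$ contains a fibre of $\pi$.
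\end{proof}

\begin{remarks}
\begin{enumerate}
\item The rank assumption is necessary. The fundamental group of a closed surface of genus two maps onto the free group $F_2$ with infinite kernel. The resulting action on the boundary of $F_2$ is minimal, proximal and tame. It has no factor map onto the circle $G/P$, on which the surface group acts effectively.
\item Almost one-to-one extensions cannot be avoided. Code the action of $\SL_n(\Z)$ on the sphere by a hemisphere, starting from a generic point. The resulting minimal subshift factors onto the sphere. It is tame, because hemispheres form a family of finite VC-dimension. It is not standard, because a totally disconnected standard system is equicontinuous.
\item If $X$ is a topological factor of $G/P$, we can take $K$ trivial and $\Phi$ continuous. Proposition \ref{p:inj} then gives $X\cong G/Q$, which is Dani's theorem \cite{Da}.
\end{enumerate}
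\end{remarks}

Like the structure theorem for abelian groups, Theorem \ref{t:main} leaves the following question open.

\begin{question}
Which regular almost one-to-one extensions of a given standard system are tame?
\end{question}

\end{document}
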